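# Global stability of planar Cahn–Hilliard fronts in two and three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the planar front of the Cahn–Hilliard equation on $\mathbb R^d$, $d=2,3$, attracts every perturbation in $H^1\cap L^1$, of any size. The excess energy is $O(t^{-(d+1)/3})$ and the perturbation is $O(t^{-(d-1)/3})$ in $L^\infty$. Both rates are sharp, and we identify the self-similar profile. Earlier whole-space results in these dimensions required small data. In dimension two the theorem also answers a question of Korvola, Kupiainen and Taskinen.

## 1. Introduction

Consider
$$u_t=\Delta\mu,\qquad \mu=-\Delta u+W'(u),\qquad x=(y,z)\in\mathbb R^n\times\mathbb R,\quad n=d-1.\tag{CH}$$
We assume that $W$ is smooth, $W(\pm1)=0$, $W>0$ elsewhere, $W''(\pm1)>0$, and $W''(s)$ is comparable to $s^2$ for large $|s|$. The standard example is $W=\frac14(1-u^2)^2$. No symmetry is assumed.

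The planar front $\theta(z)$ is defined by $\theta'=\sqrt{2W(\theta)}$ and $\theta(0)=0$. Put $v=u-\theta$. The excess energy and the dissipation are
$$E=\int \tfrac12|\nabla v|^2+W(u)-W(\theta)-W'(\theta)v\,dx,\qquad D=\int|\nabla\mu|^2dx.$$
Let $\sigma=\int\theta'^2dz$, $\gamma=\sigma/2$, and
$$\Gamma_t(y)=(2\pi)^{-n}\int_{\mathbb R^n}e^{ik\cdot y-\gamma|k|^3t}\,dk.$$

**Theorem.** *Let $d\in\{2,3\}$ and let $K<\infty$ be arbitrary. Suppose that $v_0=u_0-\theta$ satisfies $\|v_0\|_{H^1}+\|v_0\|_{L^1}\le K$, and put $M=\int v_0\,dx$.*

1. *There is $C=C(W,K)$ such that, for $t\ge1$,*
$$E(t)\le Ct^{-(d+1)/3},\qquad \|u(t)-\theta\|_{L^\infty}\le Ct^{-(d-1)/3}.$$
*Moreover, $\|u(t)-\theta\|_{H^1}\to0$.*
2. *As $t\to\infty$, uniformly in $x$,*
$$u(x,t)=\theta(z)+\tfrac M2\,\theta'(z)\,\Gamma_t(y)+o\big(t^{-(d-1)/3}\big).\tag{1}$$
*If $M\ne0$, both rates in part 1 are attained.*
3. *If also $|x|v_0\in L^1$, the remainder in (1) is $O(t^{-(d-1)/3-1/12})$.*

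The initial state may contain droplets, overhangs and additional layers.

### Previous results

**Whole space.** Korvola, Kupiainen and Taskinen [KKT] proved (1), with the remainder in part 3, for a quartic potential and $d\ge3$. They assumed $|v_0|\le\delta(1+|x|)^{-r}$, with $r>d+1$ and $\delta$ small. Their Remark 2 notes that the nonlinearity is marginal for $d=2$ and leaves open whether the asymptotics persist there. Howard proved nonlinear stability, with decay estimates, for small perturbations in all $d\ge2$ [H1], and later for systems [H2].

**Line and cylinder.** For small perturbations in $d=1$, see [BKT, CCO, KS]. Otto and Westdickenberg [OW] and Otto, Scholtes and Westdickenberg [OSW1] obtained optimal one-dimensional rates below an energy threshold. De Luca, Goldman and Strani [DGS] treated cylinders, for perturbations that are small in $L^\infty$.

**Sharp interfaces.** Otto, Schubert and Westdickenberg [OSW2] proved $E\lesssim t^{-4/3}$ for large data for the Mullins–Sekerka flow in $\mathbb R^3$, under a dissipation and regularity hypothesis on weak solutions. The results in the plane in [COW, OSW2] require the initial interface to be a graph.

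**What is new.** The theorem removes the smallness assumption for (CH) in both physical dimensions. Parts 1 and 2 also require no spatial weights. Part 3 answers the question in [KKT] affirmatively, since their data satisfy our hypotheses after a short time. I know of no earlier large-data convergence theorem for these fronts, and no earlier proof of (1) for $d=2$. Dimensions $d\ge4$ are not treated here.

### Method

A related scheme is used by Carlen and Orlandi [CO], following [CCO], who study small perturbations for a nonlocal equation in a cylinder. Having neither a spectral gap nor an $L^1$ contraction, they couple the energy to a localization functional through an uncertainty principle. Either the dissipation is large and the energy falls, or the solution varies slowly and the bulk obeys a heat equation constrained at the front.

Our argument also pairs the energy with a localization functional and separates large from small dissipation, with three main differences.

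- A Liouville theorem shows that small dissipation alone forces a single, nearly flat layer. This replaces smallness of the data.
- A frequency cutoff at $|k|\sim t^{-1/3}$ replaces the transverse Poincaré inequality of the cylinder.
- The localization functional measures low frequencies instead of a spatial moment. This gives sharp exponents.

Time-dependent frequency cutoffs are Schonbek's Fourier splitting [S]. The use of the $\dot H^{-1}$ distance follows [OW]. Our nearly harmonic test functions are related to the duality argument of [OSW2].

## 2. Preliminaries

Constants in $\lesssim$ depend only on $W$ and $K$. We write $\|\cdot\|$ for an $L^2$ norm and $\|\cdot\|_p$ for an $L^p$ norm. A hat denotes the Fourier transform in $y$ only. We write $[\varphi]$ for the $L^2(dz)$ norm, which is a function of $y$ or of $k$. Set
$$\nu=\frac{n+2}3,\qquad \beta=\frac1{6n},\qquad a=\min_\pm\sqrt{W''(\pm1)}.$$

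Let $g=\sqrt{2W}$ on $[-1,1]$ and $g=-\sqrt{2W}$ elsewhere. Then $g$ is smooth, $gg'=W'$ and $\theta'=g(\theta)$. Let $G$ be a primitive of $g$, and define
$$F=\nabla u-g(u)e_z=(\nabla_yu,f),\qquad A=\partial_z-g'(u),\qquad A^*=-\partial_z-g'(u).$$
The Bogomolny (Modica–Mortola) factorization reads
$$E=\tfrac12\|F\|^2,\qquad \mu=-\operatorname{div}F-g'(u)f=-\Delta_yu+A^*f.\tag{2}$$
Indeed, the two energy densities differ by $\partial_z\big(G(u)-G(\theta)-\theta'v\big)$. Since $W''=g'^2+gg''$, integration by parts also gives
$$\int|\nabla\varphi|^2+W''(u)\varphi^2=Q(\varphi)-\int g''(u)f\varphi^2,\qquad Q(\varphi):=\|\nabla_y\varphi\|^2+\|A\varphi\|^2.\tag{3}$$

**The solution.** The map $N(v)=W'(\theta+v)-W'(\theta)$ is locally Lipschitz from $H^1\cap L^1$ to $L^2\cap L^1$. The standard contraction argument for
$$v(t)=e^{-t\Delta^2}v_0+\int_0^t\Delta e^{-(t-s)\Delta^2}N(v(s))\,ds$$
gives a unique local solution, continuous in $H^1\cap L^1$. For $t>0$ it is smooth with values in every $H^j$. It conserves $\int v$ and satisfies $E'=-D$. Hence
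$$v(t)=v_0+\operatorname{div}J,\qquad J=\int_0^t\nabla\mu\,ds,\qquad \|J\|\le\int_0^tD^{1/2}ds\lesssim t^{1/2}.\tag{4}$$
Since $W''$ is bounded below, $\|\nabla v\|^2\lesssim E+\|v\|^2$. Together with $\|v-v_0\|^2\le\|J\|\,\|\nabla(v-v_0)\|$, this gives
$$\|v\|_{H^1}\lesssim1+\|J\|.\tag{5}$$
Gronwall's inequality and $|N(v)|\lesssim|v|+|v|^3$ now give $\|v(t)\|_1\le V(t)$, for a finite increasing function $V\ge1$ depending only on $W$ and $K$. So the solution is global. The kernel of $e^{-t\Delta^2}$ is a Schwartz function, so the same argument with a weight preserves the condition $|x|v\in L^1$.

Finally,
$$D'=-2\int\big(|\nabla u_t|^2+W''(u)u_t^2\big),\qquad \|u_t\|^2\le D^{1/2}\|\nabla u_t\|.\tag{6}$$
Thus $D'\le CD$, and consequently
$$D(t)\le C_0\big(E(t-1)-E(t)\big)\lesssim1\qquad(t\ge1).\tag{7}$$

## 3. Small dissipation forces flatness

**Lemma 1.** *For $t\ge1$,*
$$\|u\|_{C^{1,1/2}}\lesssim1,\qquad \|F\|_\infty+\sup_y[F]\lesssim\|F\|_{H^2}\lesssim(E+D)^{1/2}.\tag{8}$$

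*Proof.* For any translate $\chi$ of a fixed cutoff function,
$$\int\chi^4\big(\tfrac12|\nabla u|^2+W(u)\big)=\tfrac12\int\chi^4|F|^2-4\int\chi^3\chi_zG(u).$$
Here $|G(u)|\lesssim1+|u|^3$ and $u^4\lesssim1+W(u)$. By Young's inequality, $u$ is bounded in $H^1$ on unit balls, uniformly in the centre.

On such balls, $W'(u)$ is therefore bounded in $L^2$, and $\mu$ in $H^{-1}$. By (7), $\mu$ is bounded in $H^1$. Interior regularity for $\Delta u=W'(u)-\mu$ bounds $u$ first in $H^2\subset L^\infty$ and then in $H^3\subset C^{1,1/2}$.

A direct computation gives
$$\Delta F=W''(u)F-\nabla\mu+\big(g'(u)\mu-g''(u)\,F\cdot(\nabla u+g(u)e_z)\big)e_z.$$
Using (2), we get $\|\Delta F\|\lesssim D^{1/2}+\|F\|_{H^1}$. Interpolation and Sobolev embedding give (8). ∎

**Lemma 2.** *For every $\delta>0$ there is $\eta=\eta(\delta,W,K)>0$ such that $t\ge1$ and $D(t)\le\eta$ imply $\|F(t)\|_\infty\le\delta$.*

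*Proof.* Suppose not. Take a sequence of counterexamples with $D\to0$, and translate them so that $|F(0)|>\delta$. By Lemma 1, a subsequence converges in $C^1_{\rm loc}$ to a bounded Lipschitz function $U$. The field $F$ of $U$ lies in $L^2$ and satisfies $F(0)\ne0$.

The chemical potential of $U$ is constant. By (2) it belongs to $H^{-1}(\mathbb R^d)$, so it vanishes. Thus $U$ is smooth and $\Delta U=W'(U)$.

We use a Pohozaev argument for the stress tensor
$$\Sigma_{ij}=\tfrac12|F|^2\delta_{ij}-F_j\,\partial_iU,\qquad \sum_j\partial_j\Sigma_{ij}=\mu\,\partial_iU=0.$$
Let $\chi$ be a cutoff equal to $1$ on $B_1$ and supported in $B_2$.

*Case $d=3$.* The two horizontal rows of $\Sigma$ are integrable. Testing them with $x_i\chi(x/L)$ and letting $L\to\infty$ gives
$$0=\int(\Sigma_{11}+\Sigma_{22})=\int f^2.$$
By (2), $\Delta_yU=0$. Since $U$ is bounded, $\nabla_yU=0$. So $F=0$, a contradiction.

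*Case $d=2$.* Modica's theorem [M] states that a bounded entire solution of $\Delta U=W'(U)$, with $W\ge0$ smooth, satisfies $\frac12|\nabla U|^2\le W(U)$. Hence
$$\Sigma_{zz}=U_y^2+W(U)-\tfrac12|\nabla U|^2\ge U_y^2.$$
Test the vertical row with $\chi(x/L)\arctan z$. Since $|\Sigma|\lesssim|F|$,
$$\int\frac{\chi(x/L)\,U_y^2}{1+z^2}\lesssim\frac1L\int_{L\le|x|\le2L}|F|\lesssim\|F\|_{L^2(|x|\ge L)}\longrightarrow0.$$
So $U_y=0$. Then $F$ is independent of $y$ and square integrable, so $F=0$, again a contradiction. ∎

We fix $\delta=\delta(W,K)$ small enough for the absorptions below, and take the corresponding $\eta$. A time $t\ge1$ is **quiet** if $D(t)\le\eta$. An interval is quiet if all its points are.

## 4. Estimates at quiet times

Define the height of the front, and related quantities, by
$$h(y)=-\frac1\sigma\int\big(G(u)-G(\theta)\big)dz,\qquad\theta_h=\theta(z-h(y)),\qquad w=u-\theta_h,\qquad \ell=1+\|h\|_\infty.$$
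Taylor's formula gives $|h|\lesssim[v]+[v]^2$, so $\ell<\infty$. Also
$$\sigma\nabla h=-\int g(u)\nabla_yu\,dz.\tag{9}$$

**Lemma 3.** *At quiet times,*
$$[w]+\sup_z|w|\lesssim[f],\qquad|\nabla h|\lesssim[F],\qquad[v]^2+[\theta_h-\theta]^2\lesssim\ell,\tag{10}$$
$$\|f\|\lesssim\|A^*f\|,\qquad\|\nabla_yu\|\lesssim\|\nabla h\|+\|\nabla_yf\|.\tag{11}$$

*Proof.* Fix $y$. Since $u(y,z)\to\pm1$ as $z\to\pm\infty$, we can choose $c$ with $u(y,c)=0$. Put $\theta_c=\theta(\cdot-c)$ and $A_c=\partial_z-g'(\theta_c)$. For $\varphi\in H^1(\mathbb R)$,
$$\varphi(z)=\frac{\varphi(c)}{\theta'(0)}\theta_c'(z)+\int_c^z\frac{\theta_c'(z)}{\theta_c'(s)}A_c\varphi(s)\,ds,\tag{12}$$
$$\varphi(z)=\int_z^{\pm\infty}\frac{\theta_c'(s)}{\theta_c'(z)}A_c^*\varphi(s)\,ds\qquad\text{if }\pm(z-c)\ge0.\tag{13}$$
On the two half-lines, $\theta'$ is comparable to $\exp(-\sqrt{W''(\pm1)}\,|z|)$. So both kernels are $O(e^{-a|z-s|})$.

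The function $\omega=u-\theta_c$ satisfies $\omega(c)=0$ and $A_c\omega=f+O(\omega^2)$. By (12), the quantity $j(L)=\sup_{|z-c|\le L}|\omega|$ satisfies $j\lesssim\delta+j^2$. It is continuous and $j(0)=0$, so $|\omega|\lesssim\delta$. Applying (12) again and absorbing the quadratic term gives
$$[\omega]+\sup_z|\omega|\lesssim[f]\lesssim1.$$
In particular $[g(u)]\lesssim1$. Since $\int(G(\theta_c)-G(\theta))\,dz=-\sigma c$, we also get
$$|h-c|\lesssim[\omega]+[\omega]^2\lesssim[f].$$
These bounds, (9), and $\int|\theta_h-\theta|\,dz=2|h|$ prove (10).

The operator $A-A_c$ is multiplication by a function of size $O(\delta)$. So (13) gives the first bound in (11).

For the second, let $\varphi=\partial_{y_i}u$, so that $A\varphi=\partial_{y_i}f$. By (12),
$$\varphi=\alpha\theta_c'+\tilde\varphi,\qquad[\tilde\varphi]\lesssim[\partial_{y_i}f]+\delta[\varphi].$$
Since $\int g(u)\theta_c'\,dz=\sigma+O(\delta)$, equation (9) gives $|\alpha|\lesssim|\nabla h|+[\tilde\varphi]$. Absorb $\delta[\varphi]$, square, and integrate in $y$. ∎

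The next lemma shows that the height is much smaller than the horizontal scale $t^{1/3}$. It requires no decay of the energy.

**Lemma 4.** *At quiet times, $\ell(t)\lesssim t^\beta$ and $\|h(t)\|\lesssim t$.*

*Proof.* By (8) and (10), $\nabla h$ is bounded in $L^2\cap L^\infty$. Morrey's inequality gives $|h(y)-h(y')|\lesssim|y-y'|^{3\beta}$, where $3\beta=\frac12$ for $n=1$ and $3\beta=\frac14$ for $n=2$.

Let $L=\max(t^{1/3},2\ell)$ and $\psi=\chi(|y-y_0|/L)\,\chi(|z|/L)$, where $0\le\chi\le1$ is a cutoff equal to $1$ on $[0,1]$. Then
$$\int(\theta_h-\theta)\chi(|z|/L)\,dz=-2h+O(1).$$
By (4) and (10),
$$\Big|\int v\psi\Big|\lesssim1+t^{1/2}L^{(n-1)/2},\qquad\Big|\int w\psi\Big|\lesssim L^{(n+1)/2}\le L^n.$$
Use $\theta_h-\theta=v-w$ and divide by $L^n$. This gives
$$|h(y_0)|\lesssim L^{3\beta}+t^{1/2}L^{-(n+1)/2}\lesssim t^\beta+\ell^{3\beta}.$$
Taking the supremum over $y_0$ proves the first claim. The second follows from $\|h\|\lesssim\ell^{1/2}\|v\|$, (4) and (5). ∎

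### An exact Gibbs–Thomson relation

As in [LM], we multiply $\mu$ by a derivative of $u$:
$$\mu u_z=-\operatorname{div}_y(u_z\nabla_yu)+\partial_z\big(W(u)+\tfrac12|\nabla_yu|^2-\tfrac12u_z^2\big).$$
Integration in $z$, together with (9), gives
$$\operatorname{div}(\sigma\nabla h-r)=\bar\mu-q,$$
where
$$r=\int f\,\nabla_yu\,dz,\qquad\bar\mu=\int\mu\,\theta'\,dz,\qquad q=\int\mu_zv\,dz.$$
In Fourier variables this becomes
$$P:=-\sigma|k|\hat h-i\frac k{|k|}\cdot\hat r,\qquad|k|P=\widehat{\bar\mu}-\hat q.\tag{14}$$
At quiet times, (8) and (10) imply
$$\|r\|_1\le E,\quad\|r\|\lesssim\|f\|,\quad\|P\|\lesssim E^{1/2},\quad\|q\|\lesssim(\ell D)^{1/2},\quad\|q\|_1\le\|v\|D^{1/2}.\tag{15}$$
The inequality $|\hat\mu(k,z)|^2\le[\hat\mu][\hat\mu_z]$ and the fundamental theorem of calculus give
$$\big\||k|^{1/2}\widehat{\bar\mu}\big\|\lesssim D^{1/2},\qquad\|2\mu(\cdot,\pm Z)-\bar\mu\|\lesssim(ZD)^{1/2}\quad(Z\ge1).\tag{16}$$

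**Lemma 5.** *At quiet times,*
$$\|\nabla_y^2u\|^2+\|\nabla_yf\|^2\lesssim(ED)^{1/2}+\|F\|_\infty E,\tag{17}$$
$$E\lesssim\|P\|^2+\|\mu\|^2+D.\tag{18}$$

*Proof.* The function $\varphi=\partial_{y_i}u$ solves $-\Delta\varphi+W''(u)\varphi=\partial_{y_i}\mu$. Inserting it in (3) gives (17).

By (2) and (11), $\|f\|\lesssim\|\mu\|+\|\Delta_yu\|$. By (14) and (15), $\|\nabla h\|\lesssim\|P\|+\|f\|$. So (11) and (17) give
$$E\lesssim\|P\|^2+\|\mu\|^2+(ED)^{1/2}+\delta E.$$
This implies (18). ∎

### The effective equation for the front

Define
$$\psi_k(z)=\tfrac12\int e^{-|k||z-s|}\theta'(s)\,ds,\qquad m(k,t)=\int\hat v(k,z,t)\,\psi_k(z)\,dz.$$
Then $(\partial_z^2-|k|^2)\psi_k=-|k|\theta'$, and
$$0\le\psi_k\le1,\qquad1-\psi_k\lesssim|k|(1+|z|),\qquad[\psi_k]\le|k|^{-1/2},\qquad[\psi_k']\le|k|^{1/2}.$$
Put $R=P-\gamma|k|m$. By (CH), $m_t=-|k|\widehat{\bar\mu}$. So (14) gives the exact equation
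$$m_t+\gamma|k|^3m=-|k|^2R-|k|\hat q.\tag{19}$$
Note also that $|m(k,t)|\le V(t)$.

**Lemma 6.** *At quiet times there is a function $b(k)\ge0$ with $\|b\|\lesssim(\ell E)^{1/2}$ such that, for $0<|k|\le1$,*
$$|m+2\hat h|\lesssim|k|^{-1/2}b,\qquad|R|\lesssim|k|^{1/2}b+E.\tag{20}$$

*Proof.* Let $Y=(\theta_h-\theta)\nabla h$. Then $\nabla_yv=\nabla_yw-\theta'\nabla h-\partial_zY$, so
$$ik\,m=ik\int\hat w\psi_k\,dz-ik\,\hat h\int\theta'\psi_k\,dz+\int\hat Y\psi_k'\,dz.$$
Since $\int\theta'\psi_k\,dz=2+O(|k|)$, the first bound holds with $b=[\hat w]+[\hat Y]+|k||\hat h|$. The estimate for $\|b\|$ follows from (10). The second bound follows from (15) and
$$R=-\gamma|k|(m+2\hat h)-i\frac k{|k|}\cdot\hat r.\qquad∎$$

## 5. Decay of the energy

For a constant $\Lambda\ge1$ to be chosen, set
$$\kappa=\Lambda t^{-1/3},\qquad\rho=\Lambda t^{-1/2},\qquad Z=C_1t^\beta.$$
By Lemma 4 we can fix $C_1$ so that $Z\ge2\ell(s)$ at every quiet time $s\le t$. We consider only $t\ge T_*\ge2$, with $T_*$ so large that $\rho Z\le\kappa Z\le1$.

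On the half-spaces $\Omega_\pm=\{\pm z>Z\}$ we use the sine transforms
$$S_\pm\varphi(k,\zeta)=\int_0^\infty\hat\varphi\big(k,\pm(Z+s)\big)\sin(\zeta s)\,ds,\qquad\zeta>0.$$
These are constant multiples of isometries on $L^2(\Omega_\pm)$. Let $\Pi=\{|k|\le\rho,\ 0<\zeta\le\rho\}$. Our localization functional is
$$\Phi(t)=\|P\|_{L^2(|k|\le\kappa)}^2+\sum_\pm\|S_\pm\mu\|_{L^2(\Pi)}^2.$$
By (14)–(16), at every quiet time $s\le t$,
$$\|\hat\mu(\cdot,\pm Z)\|_{L^2(|k|\le\rho)}\lesssim\rho E^{1/2}+(ZD)^{1/2}.\tag{21}$$
This approximate Dirichlet condition plays the role of the constraint in the uncertainty principle of [CO].

**Proposition 7 (uncertainty inequality).** *One can choose $\Lambda$ and $T_*$, depending only on $W$ and $K$, so that at all quiet times $t\ge T_*$,*
$$E\le\tfrac12tD+C\Phi.\tag{22}$$

*Proof.* Constants in this proof do not depend on $\Lambda$. By (14)–(16),
$$\|P\|^2_{L^2(|k|>\kappa)}\lesssim\kappa^{-3}D+\kappa^{-2}\ell D\lesssim\kappa^{-3}D.$$
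In the strip $|z|<Z$,
$$\int_{|z|<Z}\mu^2\le2Z\|\mu\|D^{1/2}\le\tfrac12\|\mu\|^2+2Z^2D.$$
The region $|k|>\rho$ contributes $O(\rho^{-2}D)$ to $\|S_\pm\mu\|^2$. In the region $|k|\le\rho<\zeta$ we use
$$\zeta S_+\mu=\hat\mu(k,Z)+\int_0^\infty\hat\mu_z(k,Z+s)\cos(\zeta s)\,ds$$
and its analogue for $S_-$. By (21), this region contributes at most a constant times $\rho^{-2}D+\rho^{-1}(\rho^2E+ZD)$.

Inserting these bounds in (18) gives
$$E\lesssim\Phi+\Lambda^{-2}tD+\rho E.$$
Choose $\Lambda$ large, and then $T_*$ large. ∎

From now on $\Lambda$ is fixed. Increasing $T_*$ does not change the implicit constants.

**Proposition 8 (localization).** *Let $T\ge T_*$ and let $[T,t]$ be quiet. If $E(s)\le B^2s^{-\nu}$ on $[T,t]$, then*
$$\Phi(t)^{1/2}\lesssim\big(V(T)+BT^{-1/30}\big)\,t^{-\nu/2}.\tag{23}$$

*Proof.* Keep $\kappa$, $\rho$ and $Z$ frozen at their values at time $t$. For $T\le s\le t$, Cauchy–Schwarz and $E'=-D$ give
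$$\int_s^{\min(2s,t)}D^{1/2}\le Bs^{(1-\nu)/2}.$$
Direct integration and summation over dyadic intervals yield
$$\int_T^tE^{1/2}\lesssim Bt^{1-\nu/2},\qquad\int_T^tD^{1/2}\lesssim B\log t,\qquad\int_T^t(\ell D)^{1/2}\lesssim\begin{cases}Bt^{1/12},&n=1,\\BT^{-1/8},&n=2.\end{cases}\tag{24}$$

*The front.* By (20), on $[T,t]$,
$$\|R\|_{L^2(|k|\le\kappa)}\lesssim(\kappa\ell E)^{1/2}+\kappa^{n/2}E\lesssim t^{-1/12}E^{1/2}.$$
Apply Duhamel's formula to (19), bound the exponential by $1$, and use $P=\gamma|k|m+R$. This gives
$$\|P(t)\|_{L^2(|k|\le\kappa)}\lesssim\kappa^{1+n/2}V(T)+t^{-1/12}\Big(E(t)^{1/2}+\kappa^3\int_T^tE^{1/2}\Big)+\kappa^2\int_T^t(\ell D)^{1/2}.$$
By (24), the right side is at most a constant times $(V(T)+BT^{-1/12})\,t^{-\nu/2}$.

*The bulk.* We treat $\Omega_+$; the other side is the same. On $\Omega_+$ we have $|\theta_h-\theta|\lesssim|h|e^{-az/2}$ and $|\nabla v|\lesssim|F|+|v|$. So Lemmas 3 and 4 give
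$$X(s):=\|v(s)\|_{H^1(\Omega_+)}\lesssim E(s)^{1/2}+t^{-10}\qquad(T\le s\le t).$$
Put $c_+=W''(1)$ and $\xi=(k,\zeta)$. Write $\mu=c_+v+\tilde\mu$. On $\Omega_+$,
$$\tilde\mu=-\Delta v+O(v^2)+O(e^{-aZ}|v|).$$
Integration by parts gives
$$S_+\Delta\varphi=-|\xi|^2S_+\varphi+\zeta\hat\varphi(k,Z).$$
Use this identity and the trace theorem for $\Delta v$, and use the $L^1$ norm for the quadratic term. We obtain
$$\|S_+\tilde\mu\|_{L^2(\Pi)}\lesssim\rho^{3/2}X+\rho^{d/2}X^2+e^{-aZ}X\lesssim\rho X.$$

Equation (CH) becomes
$$\partial_sS_+v+c_+|\xi|^2S_+v=-|\xi|^2S_+\tilde\mu+\zeta\hat\mu(k,Z),\qquad|S_+v(T)|\le V(T).$$
Duhamel's formula and (21) give
$$\|S_+\mu(t)\|_{L^2(\Pi)}\lesssim\rho^{d/2}V(T)+\rho E(t)^{1/2}+\rho^{5/2}\int_T^tE^{1/2}+\rho^{3/2}Z^{1/2}\int_T^tD^{1/2}+t^{-9}.$$
By (24), this is at most a constant times
$$V(T)\,t^{-d/4}+Bt^{-\nu/2-1/4}+Bt^{-3/4+\beta/2}\log t.$$
For $n=1,2$ we have $d/4\ge\nu/2$ and $\frac34-\frac\beta2\ge\frac\nu2+\frac1{24}$. This proves (23). ∎

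### Closing the estimate

Let $[T,T']$ be quiet, with $T\ge T_*$, and put $B^2=\max_{[T,T']}t^\nu E(t)$. By (22) and (23),
$$(t^2E)'=2t\big(E-\tfrac12tD\big)\le C\big(V(T)^2+B^2T^{-1/15}\big)t^{1-\nu}.$$
Since $\nu<2$, integration gives
$$B^2\le T^\nu E(0)+C\big(V(T)^2+B^2T^{-1/15}\big).$$
Fix $T_*$ so large that the last term can be absorbed. Then, on every quiet interval starting at $T\ge T_*$,
$$E(t)\le B(T)^2\,t^{-\nu},\qquad B(T)^2:=C\big(T^\nu+V(T)^2\big).\tag{25}$$

It remains to handle the times of large dissipation. Given $T\ge T_*$, choose $T^+\ge T+1$ such that
$$C_0B(T)^2(T^+-1)^{-\nu}\le\eta.$$
If $[T,T^+]$ is quiet, then (7), (25) and the monotonicity of $E$ show that $[T,\infty)$ is quiet.

Define $T_0=T_*$ and $T_{j+1}=T_j^++1$. If $[T_j,T_j^+]$ is not quiet, then by (7) it contains a time $s_j$ with
$$E(s_j-1)-E(s_j)>\eta/C_0.$$
The intervals $(s_j-1,s_j)$ are disjoint, so this happens for at most $C_0E(0)/\eta$ indices $j$.

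Hence $[T,\infty)$ is quiet for some $T$ bounded in terms of $W$ and $K$. By (25),
$$E(t)\lesssim t^{-\nu}\qquad(t\ge1).\tag{26}$$
This is the energy bound of the theorem.

## 6. The asymptotic profile

Fix this $T$ and let $t\ge4T$. By (4), (5), (7), (8), (24) and (26),
$$\|F\|_{H^2}\lesssim t^{-\nu/2},\qquad\|v\|+\|J\|+\int_0^tD^{1/2}\lesssim\log t.\tag{27}$$
Put
$$\varepsilon=t^{-n/3-1/12},\qquad\bar\ell=\sup_{[T,t]}\ell,\qquad m_*=e^{-\gamma|k|^3(t-T)}m(k,T).$$

### Step 1: $\|w\|_\infty\lesssim\varepsilon$

For $n=1$ this follows from (8), (10) and (27).

Let $n=2$. The inequality in (6) implies $\|u_t\|^2\lesssim D+Q(u_t)$. Since $\|f\|_\infty\le\delta$, equations (3) and (6) give
$$D'\le C\|f\|_\infty D\le Ct^{-2/3}D.$$
So $D(t)\lesssim D(s)$ for $t-\frac12t^{2/3}\le s\le t$. Averaging over $s$ gives
$$D(t)\lesssim t^{-2/3}E(t/2)\lesssim t^{-2}\qquad(n=2).\tag{28}$$
By (17), $\|\nabla_yf\|\lesssim t^{-5/6}$. Splitting the frequencies at $1/t$ and $t$, we get
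$$\sup_y[f]\lesssim\int[\hat f]\,dk\lesssim t^{-1}\|f\|_{H^2}+(\log t)^{1/2}\|\nabla_yf\|\lesssim\varepsilon.$$
Now apply (10).

### Step 2: the height

We claim that
$$\int|2\hat h+m_*|\,dk\lesssim\bar\ell^{1/2}\varepsilon.\tag{29}$$
Let $k_1=t^{-1/6}$.

*Frequencies $|k|\le t^{-4}$.* These contribute $O(t^{-1})$, because $\|h\|\lesssim t$ and $|m_*|\lesssim1$.

*Frequencies $|k|>k_1$.* The contribution of $m_*$ is $O(e^{-c\sqrt t})$. For $n=1$,
$$\int_{|k|>k_1}|\hat h|\lesssim k_1^{-1/2}\|\nabla h\|\lesssim\varepsilon.$$
For $n=2$, (14)–(16) give
$$\int_{|k|>k_1}|\hat h|\lesssim k_1^{-3/2}D^{1/2}+k_1^{-1}(\ell D)^{1/2}+\|r\|_1+\|\nabla r\|\lesssim\bar\ell^{1/2}\varepsilon.$$
Here we used (28) and $\|r\|_1+\|\nabla r\|\lesssim\|F\|_{H^2}^2$.

*Frequencies $I=\{t^{-4}<|k|\le k_1\}$.* By (20),
$$\int_I|m+2\hat h|\lesssim(\ell E)^{1/2}\Big(\int_I\frac{dk}{|k|}\Big)^{1/2}\lesssim\bar\ell^{1/2}\varepsilon.$$
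To compare $m$ with $m_*$, put $\tau=t^{1/2}+t-s$. For fixed $j\ge0$,
$$\int_{|k|\le k_1}|k|^je^{-\gamma|k|^3(t-s)}dk\lesssim\tau^{-(j+n)/3}.$$
Apply Duhamel's formula to (19), and use (20) for $R$. For $q$, use the $L^2$ bound in (15) when $s\ge t/2$ and the $L^1$ bound when $s<t/2$. This gives
$$\begin{aligned}\int_I|m-m_*|\lesssim{}&\int_T^t\Big(\tau^{-(5+n)/6}(\ell E)^{1/2}+\tau^{-(2+n)/3}E\Big)ds\\&+\int_{t/2}^t\tau^{-(2+n)/6}(\ell D)^{1/2}ds+t^{-(1+n)/3}\int_T^{t/2}\|v\|D^{1/2}ds.\end{aligned}$$
Use (26) in the first integral. In the second, use Cauchy–Schwarz and $\int_{t/2}^tD\lesssim t^{-\nu}$. Each of these two integrals is $O(\bar\ell^{1/2}t^{-1/2}\log t)$ for $n=1$ and $O(\bar\ell^{1/2}t^{-3/4})$ for $n=2$. By (27), the last term is $O(t^{-(1+n)/3}\log^2t)$. This proves (29).

### Step 3: the expansion

We have $\int|m_*|\,dk\lesssim t^{-n/3}$, and $\bar\ell\lesssim t^{1/6}$ by Lemma 4. So (29) gives $\|h\|_\infty\lesssim t^{-n/3}$. It follows that $\bar\ell\lesssim1$, so the right side of (29) is $O(\varepsilon)$.

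Taylor's formula gives
$$v=-h\theta'+O(h^2)+w.\tag{30}$$
With Step 1, this proves the $L^\infty$ bound in part 1 for $t\ge4T$. Lemma 1 covers $1\le t\le4T$.

By conservation of mass and the bounds on $\psi_k$,
$$|m(k,T)-M|\lesssim\int\min\{1,|k|(1+|x|)\}\,|v(x,T)|\,dx.$$
The right side tends to $0$ as $k\to0$, and it is $O(|k|)$ if $|x|v_0\in L^1$. Hence
$$\int\big|m_*-Me^{-\gamma|k|^3t}\big|\,dk$$
is $o(t^{-n/3})$ in general, and $O(t^{-(n+1)/3})$ under the moment condition.

By (29), $h=-\frac M2\Gamma_t+o(t^{-n/3})$ uniformly, with remainder $O(\varepsilon)$ under the moment condition. Inserting this in (30) proves (1) and part 3.

### Step 4: sharpness

Let $M\ne0$. By (1), the $L^\infty$ rate is attained. The functions $y\mapsto t^{n/3}h(t^{1/3}y,t)$ converge uniformly to $-\frac M2\Gamma_1$. Their Dirichlet integrals equal $t^\nu\|\nabla h\|^2$, which is at most $Ct^\nu E$ by (10). Lower semicontinuity gives $\liminf_{t\to\infty}t^\nu E(t)>0$.

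### Step 5: convergence in $H^1$

Write $v=-h\theta'+\tilde w$. By (10) and Taylor's formula,
$$\|\tilde w\|\lesssim E^{1/2}+\|h\|_\infty\|h\|.$$
Let $\lambda=t^{-1/3}$. Testing the Fourier transform of (4) with $e^{-\lambda|z|}$ gives, for $|k|\le\lambda$,
$$|\hat h|\lesssim1+\lambda^{1/2}[\hat J]+\lambda^{-1/2}[\hat{\tilde w}].$$
For $|k|>\lambda$ we use $\|\nabla h\|\lesssim E^{1/2}$. Together with (27), this yields
$$\|h\|\lesssim\lambda^{-1}E^{1/2}+\lambda^{1/2}\log t+\lambda^{-1/2}\|h\|_\infty\|h\|.$$
For large $t$ the last term can be absorbed, so $\|h\|\to0$. Finally,
$$\|v\|_{H^1}\lesssim\|F\|+\|v\|\lesssim E^{1/2}+\|h\|\longrightarrow0.$$
This completes the proof of the theorem. ∎
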